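# Complex quantum groups and the partition function of hyperbolic 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract**

We construct the partition function of Chern-Simons theory, for real $q$ and an arbitrary complex semisimple gauge group, on hyperbolic 3-manifolds of finite volume with non-empty compact geodesic boundary. It is a Turaev-Viro sum over infinitely many representations. We prove that it converges absolutely, using the unitarity of the $6j$ symbols and the dihedral angles of the manifold. The result is a topological invariant, analytic in the holonomies of the cusps, whose expansion in $q$ has integer coefficients. The last theorem shows that long Dehn filling is integration against the Plancherel measure of the complex quantum group.

# 1 Introduction

One of the main reasons for studying complex quantum groups is the quantization of Chern-Simons theory with a complex gauge group [27], and with it $2+1$ gravity with positive cosmological constant. With this in view, Buffenoir and Roche [5] proved the Plancherel theorem for the quantum Lorentz group. Voigt and Yuncken [25] extended it to every complex semisimple group $G$. These theorems serve the Hamiltonian side of the theory, which attaches observables and states to surfaces [1, 4]. The theory should also attach amplitudes to 3-manifolds, and there is a natural candidate. The quantum group $G_q$ is the double of the compact quantum group $K_q$, so its amplitudes ought to be the Turaev-Viro sums [24] built from the representations of $K_q$. For real $q$ there are infinitely many of these, their quantum dimensions grow exponentially, and the sums diverge in general.

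Much is known for $G=SL(2,\mathbb C)$. Frohman and Kania-Bartoszyńska [11] proved convergence for efficient triangulations. For cusped manifolds their invariant is the 3D index of Dimofte, Gaiotto and Gukov [9, 14], whose invariance on canonical decompositions is proved in [13]. Gang and Yonekura [12] proposed a Dehn filling formula, which Celoria, Hodgson and Rubinstein [6] proved for a class of triangulations. For $|q|=1$ there are parallel constructions by Andersen and Kashaev [3] and by Liu, Ming, Sun, Wu and Yang [19]. All these works depend on an explicit formula for the weight of a tetrahedron. So does the proposal of [8] for cusped manifolds and $SL(N,\mathbb C)$. For a general group no such formula is available and the multiplicities are unbounded. As far as we know, no convergence theorem has been obtained in this generality.

We prove three results, for every $G$ and every $0<q<1$. Let $X$ be a hyperbolic 3-manifold of finite volume with non-empty compact geodesic boundary, possibly with cusps. First, the Turaev-Viro sum of $X$ converges absolutely, with any observable inserted on the boundary and any unitary holonomy at the cusps, and it is a topological invariant (Theorem 3). Second, its Fourier coefficients have expansions in $\mathbb Z[[q]]$ (Theorem 7). Third, the invariant of a long Dehn filling of $X$ is the integral of the invariant of $X$ against the Plancherel measure of $G_q$ (Theorem 8). This gives the measure of [5, 25] a topological meaning and extends the formula of Gang and Yonekura to all groups, for this class of manifolds.

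No $6j$ symbol is ever computed. A tetrahedron has three pairs of opposite edges, and each pair gives a classical unitarity bound. We show that the dihedral angles combine these bounds so that they cancel the quantum dimensions with an exponential margin. The use of angles to make a state sum converge, and of a canonical decomposition to make it an invariant, is borrowed from [3, 13, 19]. Canonical decompositions of long fillings were described by Guéritaud and Schleimer [15] for generic cusped manifolds. We prove a weaker description, which needs no genericity.

Our results have two limits. We do not treat closed manifolds, or manifolds whose only ends are cusps. We also do not prove that every convergent triangulation gives the same sum as the canonical decomposition.

# 2 Coloured graphs

This section recalls the graphical calculus in the form we need. General references are [20] for the category and [23] for the graphs.

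## 2.1 Representations and multiplicity spaces

Let $G$ be simply connected, with compact form $K$, maximal torus $T\subset K$, weight lattice $P$ and Weyl group $W$. Let $\rho$ be the half sum of the positive roots, and give the short roots square length 2. We fix $0<q<1$. The category $\mathcal C$ consists of the finite dimensional unitary representations of $K_q$, and $V_\lambda$ is the irreducible one of highest weight $\lambda$.

Let $\kappa$ act on vectors of weight $\nu$ by $q^{(2\rho,\nu)}$. The dual of $V$ is the conjugate Hilbert space $\bar V$, with opposite weights. Our conventions are such that, in an orthonormal basis, the duality vectors are

$$\sum_i \kappa^{1/2}e_i\otimes\bar e_i,\qquad \sum_i\bar e_i\otimes\kappa^{-1/2}e_i. \tag{1}$$

The quantum dimension is $d_\lambda=\mathrm{tr}_{V_\lambda}\kappa$. We measure weights with the norm $|\nu|=\max_{w\in W}(2\rho,w\nu)$. The weights of $V_\lambda$ have norm at most $|\lambda|$, and

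$$q^{-|\lambda|}\le d_\lambda\le q^{-|\lambda|}\dim V_\lambda. \tag{2}$$

The ordinary dimension $\dim V_\lambda$ is bounded by a polynomial in $|\lambda|$. If $V_\lambda\otimes V_\mu\otimes V_\nu$ has a non zero invariant vector, then $|\lambda|,|\mu|,|\nu|$ satisfy the triangle inequalities.

We write $H(V_1,\dots,V_n)$ for the Hilbert space of invariant vectors in $V_1\otimes\dots\otimes V_n$. Moving the first factor to the end and applying $\kappa^{-1}$ to it is a unitary map between such spaces, so only the cyclic order matters. Let $\xi\circ\zeta$ denote the contraction of two vectors along a leg of colour $\nu$. The fusion rule says that

$$\bigoplus_\nu H(\dots,V_\nu)\otimes H(\bar V_\nu,\dots)\longrightarrow H(\dots,\dots),\qquad \xi\otimes\zeta\mapsto d_\nu^{1/2}\,\xi\circ\zeta \tag{3}$$

is unitary.

A *coloured graph* on an oriented surface has an object of $\mathcal C$ on each oriented edge and a vector of the corresponding space $H$ at each vertex. On the sphere it has a numerical value. The value of two vertices joined by all their legs is the scalar product, read as a pairing of $H$ with its conjugate. The *skein class* of a graph is its class modulo isotopy and the relations of $\mathcal C$ inside discs.

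## 2.2 Graphs on handlebodies

Let $\Phi$ be a coloured graph on the boundary of a 3-manifold $Y$, and let $F\subset Y$ be a proper disc whose boundary crosses edges of colours $V_1,\dots,V_n$. To *cut along $F$* means the following. We attach the two sets of loose ends to two new vertices, colour these by $\xi_i$ and $\bar\xi_i$, and sum over an orthonormal basis $(\xi_i)$ of $H(V_1,\dots,V_n)$. This operation respects skein classes. If $Y$ is a handlebody, we cut it into balls and multiply the values on their boundaries. This defines a number $\langle\Phi\rangle_Y$.

**Proposition 1** ([7]): *The number $\langle\Phi\rangle_Y$ does not depend on the discs.*

All the sums involved are finite. The same is true in the following standard identity.

**Lemma 1:** Cancellation of a handle

*Let $Y$ be a handlebody, and let $m\subset\partial Y$ be a simple closed curve which is disjoint from $\Phi$ and meets the boundary of a proper disc $F$ exactly once. Let $Y'$ be obtained by attaching a 2-handle along $m$, and let $m_\lambda$ be the curve $m$ with colour $V_\lambda$. Then*

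$$\sum_\lambda d_\lambda\,\langle\Phi\cup m_\lambda\rangle_Y=\langle\Phi\rangle_{Y'}. \tag{4}$$

Proof: Cut along $F$, obtaining a handlebody $Y_0$. The curve $m$ becomes an edge joining the two new vertices. By (3), the sum over $\lambda$ and over the basis replaces these vertices and this edge by the strands of $\Phi$ which crossed $\partial F$, now running along $m$. The usual homeomorphism $Y'\cong Y_0$ carries $\Phi$ to this graph. □

## 2.3 Graphs on a flat torus

On an oriented Euclidean torus $E$ there is another evaluation, the vertex model (compare [17]). Draw the graph with straight edges, placing a vector (1) at each bend. Suppose that the legs of a vertex $\xi$ leave it in the directions $\psi_1\le\dots\le\psi_n\le\psi_1+2\pi$. We replace $\xi$ by the tensor

$$\xi^\psi=(\kappa^{\psi_1/2\pi}\otimes\dots\otimes\kappa^{\psi_n/2\pi})\,\xi. \tag{5}$$

This tensor depends only on the angles between consecutive legs. We contract all these tensors with the ordinary pairing $V\otimes\bar V\to\mathbb C$. By (1), an edge whose total turning is zero acts as the identity.

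Expand the contraction in orthonormal weight bases. Each term puts a weight on every edge, and so defines a class $\gamma\in H_1(E;P)$. Let $\langle\Phi\rangle_\gamma$ be the sum of the terms of class $\gamma$, and put

$$\langle\Phi\rangle_E(t)=\sum_\gamma\langle\Phi\rangle_\gamma\,t^\gamma,\qquad t\in H^1(E;T)\cong T\times T. \tag{6}$$

When all legs at a vertex point up or down, $\xi^\psi$ is the matrix of the corresponding intertwiner. Thus (6) is the usual calculus of planar diagrams, applied with a fixed vertical direction on $E$. It depends only on the skein class of $\Phi$, and it is unchanged by a linear deformation of the metric.

# 3 Characters and the solid torus

We now compare the two evaluations of a graph on a torus. The comparison is a restatement of the Plancherel theorem, which we recall from [25]. For $SL(2,\mathbb C)$ it is Theorem 7 of [5].

The convolution algebra of $G_q$ is spanned by the products $uy$, where $u$ is a matrix coefficient of $K_q$ and $y\in\bigoplus_\lambda\mathrm{End}(V_\lambda)$. The unitary principal series $\pi_{\mu,t}$, with $\mu\in P$ and $t\in T$, acts on the matrix coefficients whose right vector has weight $\mu$. This space is $\bigoplus_A A^*\otimes A[\mu]$, the sum being over irreducible $A$. An element $y$ acts on the factor $A^*$, and $u$ acts by

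$$u\cdot c=u_{(1)}\,c\,S(u_{(3)})\;u_{(2)}(\kappa^{\pm1}t),$$

the sign depending on the convention for the coproduct. The Plancherel density is

$$m_\mu(t)=\frac1{|W|}\prod_{\alpha>0}\Big|q^{\frac{(\alpha,\mu)}2}t^{\frac\alpha2}-q^{-\frac{(\alpha,\mu)}2}t^{-\frac\alpha2}\Big|^2=\frac1{|W|}\sum_{w,w'}\det(ww')\,q^{(w\rho+w'\rho,\mu)}\,t^{w\rho-w'\rho}. \tag{7}$$

The theorem states that $\omega\mapsto\sum_\mu\int_T\mathrm{tr}(\pi_{\mu,t}(\omega)\kappa)\,m_\mu(t)\,dt$ is a Haar weight of the convolution algebra. In particular it vanishes on $uy$ when $u$ is a coefficient of a non trivial irreducible representation.

Let $(a,b)$ be a basis of $H_1(E;\mathbb Z)$. We set

$$\chi_\Phi(\mu,t)=\sum_{\nu\in P}\langle\Phi\rangle_{\mu\otimes a+\nu\otimes b}\;t^\nu.$$

**Theorem 2:** Evaluation on a solid torus

*Let $U$ be the solid torus with boundary $E$ and meridian $a$. For every coloured graph $\Phi$ on $E$,*

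$$\langle\Phi\rangle_U=\sum_{\mu\in P}\int_T\chi_\Phi(\mu,t)\,m_\mu(t)\,dt. \tag{8}$$

Proof: Both sides depend only on the skein class. We may therefore assume that $\Phi$ has one vertex and two straight edges, an edge parallel to $a$ with irreducible colour $A$ and an edge parallel to $b$ with irreducible colour $B$. The vertex is an intertwiner $\varphi:B\otimes A\to A\otimes B$. By the definition of the vertex model, $\chi_\Phi(\mu,t)$ is the trace on $A[\mu]$ of

$$D_t(v)=\sum_i(1\otimes e_i^*)\,\varphi(te_i\otimes v),$$

where $(e_i)$ is a basis of $B$.

If $B$ is trivial and $\varphi=1$, the left side of (8) is $d_A$. By (7) the right side is $|W|^{-1}\sum_{\mu,w}\dim A[\mu]\,q^{(2w\rho,\mu)}$, which is also $d_A$.

If $B$ is not trivial, the left side vanishes, because the meridian crosses only $B$. Let $c(\ell,v)$ be the matrix coefficient defined by $\ell\in A^*$ and $v\in A[\mu]$. A coefficient $u_{jl}$ of $B$ sends it to a coefficient of $B\otimes A\otimes B^*$ whose right vector is $\sum_i\kappa^{\pm1}te_i\otimes v\otimes e_i^*$. Closing the leg $B$ of $\varphi$ gives an intertwiner $\tilde\varphi:B\otimes A\otimes B^*\to A$. It maps this vector to $D_t(v)$, since the duality map cancels the factor $\kappa^{\pm1}$.

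Expanding $\ell\circ\tilde\varphi$ in a basis of $B^*\otimes B$, we obtain elements $y_{jl}$, independent of $\mu$ and $t$, such that $\omega=\sum u_{jl}y_{jl}$ sends $c(\ell,v)$ to $c(\ell,D_tv)$ and kills the other isotypic components. Hence $\mathrm{tr}(\pi_{\mu,t}(\omega)\kappa)=d_A\,\chi_\Phi(\mu,t)$. The right side of (8) now vanishes by the Plancherel theorem. □

# 4 The partition function

## 4.1 The state sum

Let $X$ be a connected, oriented, complete hyperbolic 3-manifold of finite volume, whose boundary $\Sigma$ is totally geodesic, compact and non-empty. It has $k\ge0$ cusps, with horospherical tori $E_1,\dots,E_k$.

The *cut locus* $\mathcal L$ is the set of points with at least two shortest paths to $\Sigma$. It is a complex of totally geodesic polygons. By a theorem of Kojima [18], see also [10], it is dual to a canonical decomposition of $X$ into convex cells. In the projective model, the vertices of a cell are poles of lifts of $\Sigma$, and the cell is truncated along these planes. The only exceptions are the cells which meet a cusp. They are pyramids with an ideal apex, and their bases project to a tessellation of $E_j$ by Euclidean polygons.

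By *edges* and *faces* we mean those which do not end at a cusp. They are dual to the 2-cells and the 1-cells of $\mathcal L$. Let $\Gamma$ be the set of edges, and let $Y$ be the complement in $X$ of thin tubes around them. The faces cut $Y$ into balls and products $E_j\times[0,\infty)$. We evaluate a graph on $\partial Y$ by cutting along all faces, using the value on the sphere for each ball, and using (6) for each cusp. The result is written $\langle\,\cdot\,\rangle_Y(t)$, with $t\in\prod_jH^1(E_j;T)$.

A *colouring* $\lambda$ gives a highest weight $\lambda_e$ to the oriented meridian of each edge $e$. We write $m_\lambda$ for the union of the coloured meridians, and $\|\lambda\|=\max_e|\lambda_e|$. Let $f$ be a coloured graph on $\Sigma$ which avoids the tubes. Such graphs are the observables of [1]. We define

$$w(\lambda;f,t)=\prod_{e\in\Gamma}d_{\lambda_e}\;\langle f\cup m_\lambda\rangle_Y(t),\qquad Z(X;f,t)=\sum_\lambda w(\lambda;f,t). \tag{9}$$

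If there are no cusps, all cells are tetrahedra and $f$ is empty, then $w$ is the usual Turaev-Viro weight. We write $w_\gamma$ and $Z_\gamma$ for the coefficients of $t^\gamma$.

**Theorem 3:** Existence of the partition function

*For every $G$ and every $0<q<1$, the series $Z(X;f,t)$ converges absolutely. It extends to a holomorphic function of $t$ on a neighbourhood of $T^{2k}$ in its complexification. It depends only on the skein class of $f$ in $\Sigma$, and it is invariant under orientation preserving homeomorphisms.*

The proof rests on three estimates.

## 4.2 Convergence

**Lemma 4:** The tetrahedron

*Consider the graph dual to a tetrahedron, with colours $\lambda_e$ and unit vectors at its four vertices. Let $\theta_e\ge0$ be angles whose sum at each vertex of the tetrahedron is at most $(1-\eta)\pi$, where $0\le\eta\le1$. The value $\mathrm{Tet}$ of the graph satisfies*

$$|\mathrm{Tet}|\le q^{\frac1{2\pi}\sum_e\theta_e|\lambda_e|+\frac\eta2\max_e|\lambda_e|}. \tag{10}$$

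Proof: Put $\ell_{ij}=|\lambda_{ij}|$. Number the vertices so that $Q=\ell_{12}+\ell_{34}$ is the largest of the three sums over opposite edges. Contract the two faces which share the edge $12$, and the two faces which share the edge $34$. By (3) we obtain vectors of norms $d_{\lambda_{12}}^{-1/2}$ and $d_{\lambda_{34}}^{-1/2}$, and $\mathrm{Tet}$ is their pairing. Hence $|\mathrm{Tet}|\le q^{Q/2}$ by (2).

We may assume the triangle inequalities on the four faces. The six numbers defined by

$$2s_1=\ell_{13}+\ell_{14}-\ell_{34},\qquad 2s_2=\ell_{23}+\ell_{24}-\ell_{34},\qquad 2y=Q-\ell_{13}-\ell_{24},$$
$$2s_3=\ell_{13}+\ell_{23}-\ell_{12},\qquad 2s_4=\ell_{14}+\ell_{24}-\ell_{12},\qquad 2z=Q-\ell_{14}-\ell_{23}$$

are then non negative. The difference $\ell_{ij}-s_i-s_j$ equals $y+z$ on the edges $12$ and $34$, equals $z$ on $13$ and $24$, and equals $y$ on $14$ and $23$. In particular $Q=\sum s_i+2y+2z$.

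In $\sum\theta_{ij}\ell_{ij}$, the coefficient of $s_i$ is the angle sum at the vertex $i$. The coefficients of $y$ and $z$ are at most the sum of all six angles, which is at most $2(1-\eta)\pi$. Thus $\sum\theta_{ij}\ell_{ij}\le(1-\eta)\pi Q$. Since $Q\ge\max\ell_{ij}$, this gives (10). □

**Lemma 5:** The triangular pyramid

*Consider a Euclidean triangle with angles $\phi_1,\phi_2,\phi_3$ and colours $\lambda_{ij}$ on its sides. Let $\xi$ be a unit vector at the dual vertex, with legs perpendicular to the sides. Let $\theta_{ij}$ be angles such that $\phi_i+\theta_{ij}+\theta_{il}\le(1-\eta)\pi$ whenever $\{i,j,l\}=\{1,2,3\}$, where $\eta\ge0$. Then every coefficient of $\xi^\psi$ in orthonormal weight bases is bounded by the right side of (10), the sum and the maximum being over the three sides.*

Proof: The angle between the legs $ij$ and $il$ is $\pi-\phi_i$. Suppose first that $\phi_1=\pi$ and $\phi_2=\phi_3=0$. Then two legs point up and the leg $23$ points down. So $\xi^\psi$ is the matrix of an intertwiner from an irreducible module of quantum dimension $d_{\lambda_{23}}$ to the tensor product of the two others. By Schur's lemma and $\|\xi\|=1$, this intertwiner is $d_{\lambda_{23}}^{-1/2}$ times an isometry. Its coefficients are at most $q^{|\lambda_{23}|/2}$.

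The same holds at the other two corners of the simplex $\sum\phi_i=\pi$. By (5), the logarithm of the modulus of a non zero coefficient is an affine function of $\phi$. Every coefficient is therefore at most $q^{\sum_i\phi_i|\lambda_{jl}|/2\pi}$.

By the triangle inequalities, $|\lambda_{ij}|=s_i+s_j$ with $s_i\ge0$. It follows that

$$\sum_i\phi_i|\lambda_{jl}|-\sum_{i<j}\theta_{ij}|\lambda_{ij}|=\sum_is_i(\pi-\phi_i-\theta_{ij}-\theta_{il})\ge\eta\pi\max|\lambda_{ij}|.\qquad\square$$

**Lemma 6:** Decay of the weights

*There is $\eta>0$, depending only on $X$, such that for all $t\in T^{2k}$*

$$|w(\lambda;f,t)|\le C(1+\|\lambda\|)^n\,q^{\eta\|\lambda\|/2}. \tag{11}$$

*Here $C$ and $n$ do not depend on $\lambda$ or $t$. If $f$ is empty, they do not depend on $q$ either.*

Proof: Suppose first that $f$ is empty. We ignore factors which are polynomial in $\|\lambda\|$ and independent of $q$. The dimensions of the spaces $H$ and of the modules involved are such factors.

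Triangulate each compact cell separately. To do so, choose a vertex $v$, triangulate the faces containing $v$ by diagonals from $v$, triangulate the other faces by any diagonals, and take the cone from $v$. Triangulate each pyramid by diagonals of its base. The triangulations need not match across faces.

Distinct lifts of $\Sigma$ are disjoint, so all the simplices obtained are truncated hyperbolic tetrahedra. At a truncated vertex, the three dihedral angles are the angles of a hyperbolic triangle. Choose $\eta>0$ such that all these angle sums are at most $(1-\eta)\pi$.

Consider a compact cell. By (3), the space attached to each of its faces has an orthonormal basis made of contractions of trivalent vertices, with a factor $d_\nu^{1/2}$ for each diagonal of colour $\nu$. On such vectors, the value of the cell is a sum of products of tetrahedra, with a factor $d_\nu$ for each interior edge of colour $\nu$. This follows from Proposition 1 and Lemma 1. Indeed each interior edge $vv'$ can be cancelled against a triangle $vv'v''$ in which $v''$ is combinatorially closer to $v$ on the boundary of the cell. The same triangles bound the new colours by a multiple of $\|\lambda\|$, so the number of terms is polynomial.

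Apply Lemma 4 to each tetrahedron. The dihedral angles add up to $2\pi$ around an interior edge, and to $\pi$ along a diagonal. By (2), the resulting powers of $q$ cancel the factors $d_\nu$ and $d_\nu^{1/2}$. The value of the cell on unit vectors is therefore bounded by

$$q^{\frac1{2\pi}\sum_e\theta_e|\lambda_e|+\frac\eta2\max_e|\lambda_e|}, \tag{12}$$

where $e$ runs over its own edges and $\theta_e$ are its dihedral angles.

Consider next a cusp. We draw the graph dual to the triangulated torus with its legs perpendicular to the sides, joining them by curves of total turning zero. The Euclidean angles $\phi_i$ are the dihedral angles at the vertical edges, so Lemma 5 applies to each triangle. The diagonals cancel as before, and $t$ contributes only phases. We obtain the product of the bounds (12) over the pyramids.

Finally, the dihedral angles around an edge $e\in\Gamma$ add up to $2\pi$. They contribute $q^{|\lambda_e|}$, which cancels the factor $d_{\lambda_e}$ in (9). What remains is at most $q^{\eta\|\lambda\|/2}$.

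Now let $f$ be arbitrary. After cutting, the meridians divide the boundary of each piece into discs. The graph $f$ meets each disc in a fixed diagram, whose free ends are attached to the new vertices. Push this diagram into one corner of the disc, with its strands following the sides. Each vertex vector is then composed with a morphism of bounded norm, and each edge carries a module $N\otimes V_{\lambda_e}\otimes N'$ with $N,N'$ fixed. This module has a bounded number of irreducible summands, whose highest weights are at bounded distance from $\lambda_e$. So each piece is a bounded sum of pieces without $f$, to which the previous estimates apply. Only the constant $C$ changes. □

Proof of Theorem 3: The number of colourings with $\|\lambda\|\le R$ is polynomial in $R$, so (11) gives absolute and uniform convergence on $T^{2k}$. The Fourier coefficients $w_\gamma(\lambda;f)$ obey the same bound.

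Let $L_j$ be the total length of the graph dual to the tessellation of $E_j$. If $w_\gamma(\lambda;f)\ne0$, then $\gamma_j$ is represented by a cycle on this graph whose coefficients have norm at most $\|\lambda\|+C$. For every constant 1-form $\sigma$ of length one on $E_j$ we therefore have

$$|\sigma(\gamma_j)|\le L_j(\|\lambda\|+C). \tag{13}$$

Together with (11), this shows that $Z_\gamma$ decays exponentially in $\gamma$. The holomorphic extension follows.

Each term of (9) depends only on the skein class of $f\cup m_\lambda$ in $\partial Y$. It remains to move a strand $N$ of $f$ across the end of an edge $e$. Fuse $N$ with the meridian of $e$ along a short arc. The term in which $e$ has colour $\nu$ becomes a finite sum $\sum_{\nu'}c(\nu,\nu')$, where $c(\nu,\nu')$ contains the projection of $V_\nu\otimes N$ onto its component of type $\nu'$. This projection has norm at most one, so the proof of (11) also bounds $c(\nu,\nu')$.

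In $c(\nu,\nu')$ the meridian consists of two arcs of colours $\nu$ and $\nu'$, and by (3) the graph has weight $d_\nu d_{\nu'}$. Exchanging the roles of the two arcs, we see that $\sum_\nu c(\nu,\nu')$ is the term of colour $\nu'$ with $N$ on the other side of $e$. The double series converges absolutely, so the two partition functions agree.

By Mostow rigidity applied to the double, and by Waldhausen's theorem [26], a homeomorphism between two such manifolds is isotopic to an isometry. An isometry preserves the canonical decomposition and the flat structures of the cusps. □

## 4.3 The expansion in $q$

**Theorem 7:** Integrality

*Let $f$ be empty. For each $\gamma$, the sum $\sum_\lambda w_\gamma(\lambda)$ converges in $\mathbb Z[[q]]$. This series is a topological invariant, and it is the asymptotic expansion of $Z_\gamma(X)$ as $q\to0$. Its constant term is $1$ for $\gamma=0$, and $0$ otherwise.*

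Proof: As a function of $q$, the weight $w_\gamma(\lambda)$ belongs to the ring $\mathcal R=\mathbb Z[q^{\pm1},(1-q^n)^{-1}:n\ge1]$, which is contained in $\mathbb Z((q))$; see Section 7.1. The constants in (11) do not depend on $q$. Letting $q\to0$, we find that this rational function vanishes to order at least $\eta\|\lambda\|/2$. The series therefore converges formally, and only the trivial colouring contributes to its constant term. For $q\le1/2$, (11) also bounds the sum over $\|\lambda\|\ge R$ by a constant times $q^{\eta R/2}$. This proves the asymptotic statement, and invariance follows from Theorem 3. □

# 5 Dehn filling

Choose a slope $a_j$ on each torus $E_j$, and complete it to a basis $(a_j,b_j)$ of $H_1(E_j;\mathbb Z)$. Let $X'$ be the filled manifold. If all the slopes are long, Thurston's theorem [22], applied to the double, shows that $X'$ is hyperbolic with geodesic boundary. It has its own canonical decomposition, and hence its own invariant $Z(X';f)$. For $\mu\in P^k$ and $t\in T^k$ we put

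$$\hat Z(X;f;\mu,t)=\sum_{\nu\in P^k}Z_{\mu\otimes a+\nu\otimes b}(X;f)\;t^\nu.$$

In view of Section 3, this may be read as the amplitude of $X$ with the principal series $\pi_{\mu_j,t_j}$ at the $j$-th cusp.

**Theorem 8:** Dehn filling and the Plancherel measure

*There is a number $L$, depending only on $X$, with the following property. If all the slopes $a_j$ are longer than $L$, then for every $G$, every $0<q<1$ and every $f$,*

$$Z(X';f)=\sum_{\mu\in P^k}\int_{T^k}\hat Z(X;f;\mu,t)\prod_{j=1}^km_{\mu_j}(t_j)\,dt. \tag{14}$$

*The sum over $\mu$ converges absolutely.*

The number of edges of the canonical decomposition of $X'$ is not bounded as the slopes vary. The next lemma shows that all the additional edges can be cancelled.

**Lemma 9:** The edges of a long filling

*If the slopes are long enough, $\Gamma$ is isotopic in $X'$ to a subset of the set $\Gamma'$ of canonical edges of $X'$. The other edges can be numbered $e_1,\dots,e_p$ so that each $e_i$ occurs exactly once on the boundary of some face $F_i$, and $F_i$ contains no $e_l$ with $l>i$.*

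Proof: As the lengths of the slopes tend to infinity, the metric of $X'$ converges smoothly to that of $X$ on every compact set. The rest of $X'$ consists of tubes around short geodesics, the cores. Let $\delta$ be the distance to $\Sigma$. At a point $x$, let $u_1,u_2,\dots$ be the initial unit vectors of the shortest paths to $\Sigma$.

An interior point of a 2-cell of $\mathcal L$ has exactly two nearest lifts of $\Sigma$, and all other lifts are strictly farther. Hence every 2-cell of $\mathcal L$ persists in the cut locus $\mathcal L'$ of $X'$, which proves the first assertion. Call the other 2-cells of $\mathcal L'$ *new*. For the same reason, inside any fixed compact set the new cells lie in an arbitrarily thin neighbourhood of the 1-skeleton of $\mathcal L$.

It is enough to show that every non-empty union $S$ of closed new cells has a free edge, that is, a 1-cell at which exactly one sheet belongs to $S$. We can then remove the new cells one at a time, and the dual edges and faces are the required $e_i$ and $F_i$. Suppose that $S$ has no free edge.

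*Directions inside a tube.* Let $r$ be the distance to the core, and let $R$ be the distance from the core to $\Sigma$. In the cover associated with the core, the torus $r=R$ touches a lift of $\Sigma$. This torus converges to a horospherical torus of $X$, so its diameter is bounded. Starting from $x$, we can reach the point of contact by moving first along the torus through $x$ and then radially. This gives

$$\delta\le R-r+\epsilon,\qquad\epsilon=Ce^{r-R}.$$

Let $\vartheta$ be the angle between $u_i$ and $\nabla r$. The end of the corresponding shortest path is at distance at least $R$ from the foot of $x$ on the core. By the law of cosines,

$$\cosh(\delta+r-\epsilon)\le\cosh(\delta+r)-(1-\cos\vartheta)\sinh r\sinh\delta.$$

Hence $1-\cos\vartheta\le\epsilon(\coth r+\coth\delta)$. Since $\epsilon$ is small when $\delta$ is large, we can fix $D$, depending only on $X$, such that

$$\delta>D,\ \ r>\tfrac1{10}\quad\Longrightarrow\quad\langle u_i,\nabla r\rangle>\tfrac12\ \text{ for all }i. \tag{15}$$

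*An auxiliary function.* When the slopes are long enough, there is a smooth function $\beta$ on a neighbourhood of $S$ with two properties. First, $|\nabla\beta|<1/2$. Second, at every point of $S$ where $\delta\le D$ or $r\le1/10$, the Hessian of $\beta$ is greater than $1$ on the unit vectors of some two dimensional subspace. This function is constructed in Section 7.2.

*The minimum of $\delta-\beta$.* Let $x$ be a point where $\delta-\beta$ attains its minimum on the compact set $S$. Near $x$ we have $\delta=\min_i\delta_i$, where $\delta_i$ is the distance to a plane and $\nabla\delta_i(x)=-u_i$. Each function $\delta_i-\beta$ has a local minimum on $S$ at $x$.

Near $x$, the set $S$ is the geodesic cone over a graph in the unit tangent sphere. This graph is contained in the boundaries of the spherical Voronoi regions of the $u_i$. It has no vertex of valence one, so it contains an embedded circle. Each side of this circle contains some $u_i$. Say that $u_1$ and $u_2$ lie on opposite sides.

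Put $g_i=u_i+\nabla\beta(x)$. By minimality, the circle avoids the open hemisphere $\{\langle g_i,\cdot\rangle>0\}$. This hemisphere contains $u_i$, because $|\nabla\beta|<1/2$. The hemispheres for $i=1$ and $i=2$ thus lie on opposite sides of the circle, and so they are disjoint. It follows that $g_1$ and $g_2$ point in opposite directions, and that the circle is the great circle orthogonal to them. In particular $S$ contains a totally geodesic disc centred at $x$.

If $\delta(x)>D$ and $r(x)>1/10$, then (15) gives $\langle g_i,\nabla r\rangle>0$ for $i=1,2$, which is impossible. Otherwise the disc has a unit tangent vector on which the Hessian of $\beta$ exceeds $1$. The Hessian of $\delta_1$ is at most $\tanh\delta_1<1$. So $\delta_1-\beta$ has negative second derivative at $x$ along a geodesic in $S$, which contradicts minimality. □

Proof of Theorem 8: By Theorem 3, the sum defining $Z(X';f)$ over the colourings of $\Gamma'$ converges absolutely, so we may perform it in any order. Sum over the colours of $e_p,e_{p-1},\dots,e_1$ in turn. The face $F_i$ does not meet the edges already removed, so Lemma 1 applies at each step. We obtain

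$$Z(X';f)=\sum_{\lambda}\prod_{e\in\Gamma}d_{\lambda_e}\,\langle f\cup m_\lambda\rangle_{Y'},$$

where $\lambda$ now colours $\Gamma$, and the handlebody $Y'$ is the exterior of $\Gamma$ in $X'$.

By Proposition 1 we may evaluate on $Y'$ by cutting along the faces of $X$. The pieces are the same balls as in (9), together with a solid torus in place of each cusp. Theorem 2 then gives

$$Z(X';f)=\sum_\lambda\sum_{\mu,\nu}w_{\mu\otimes a+\nu\otimes b}(\lambda;f)\prod_j\int_Tt^{\nu_j}m_{\mu_j}(t)\,dt. \tag{16}$$

It remains to exchange the sums. By (7), the $j$-th integral vanishes unless $|\nu_j|\le|2\rho|$, and it is at most $|W|\,q^{-|\mu_j|}$. Apply (13) to the unit form $\sigma$ in the direction of $a_j$. If $l_j$ is the length of $a_j$, then $\sigma(\gamma_j)=l_j\mu_j+\sigma(b_j)\nu_j$. In every non zero term of (16) we therefore have

$$|\mu_j|\le\frac{L_j}{l_j}\|\lambda\|+C',$$

with $C'$ independent of $\lambda$. By (11), the triple series converges absolutely as soon as $\sum_jL_j/l_j<\eta/2$. This condition, like the conclusion of Lemma 9, involves only $X$ and the slopes. Summing first over $\lambda$ gives (14). □

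For $G=SL(2,\mathbb C)$, with fundamental weight $\varpi$, the integral in (16) equals $\frac12(q^n+q^{-n})$ for $(\mu,\nu)=(n\varpi,0)$. It equals $-\frac12$ for $\nu=\pm2\varpi$, and it vanishes otherwise. Up to conventions on $q$ and on signs, this is the kernel of Gang and Yonekura [12].

# 6 Conclusion

The convergence of these amplitudes comes from the interplay of unitarity with negative curvature. For manifolds without cusps, the estimates use nothing about $\mathcal C$ beyond unitarity, the triangle inequalities, the exponential growth of quantum dimensions, and the polynomial growth of the number of colours and of the multiplicities.

The main problem left open is to remove the geodesic boundary. Suppose that the only ends of the manifold are cusps. Lemma 4 with $\eta=0$ still shows that the Turaev-Viro weights of a geometric ideal decomposition are polynomially bounded. The sum thus converges after inserting $q^{s\|\lambda\|}$, for any $s>0$. In higher rank we do not know how to extract its leading term as $s\to0$. Closed manifolds would then have to be reached through (14).

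It would also be interesting to know whether all convergent triangulations give the same sum, whether the series of Theorem 7 converge in the whole unit disc, and whether $Z(X;\cdot)$ is a normalizable state on the geodesic boundary.

# 7 Appendix

## 7.1 The integral form

Consider Lusztig's form of the quantized enveloping algebra over $\mathcal R$. The image of $q$ in any residue field of $\mathcal R$ is not a root of unity. Over these fields the finite dimensional modules are semisimple, and the Weyl modules are irreducible [2]. Consequently, over $\mathcal R$, duals and tensor products of Weyl modules are direct sums of Weyl modules.

By Weyl's formula, $d_\lambda$ is a unit of $\mathcal R$. The spaces $H$ are thus finitely generated projective $\mathcal R$-modules, and the pairing between the spaces on the two sides of a face is perfect. The sum $\sum\xi_i\otimes\bar\xi_i$ used in a cut is the inverse of this pairing, so it is defined over $\mathcal R$.

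Graphs on the sphere are evaluated by composing intertwiners and duality maps. So are graphs on a flat torus, when they are read as planar diagrams. These evaluations do not use the Hilbert space structure, and they are defined over $\mathcal R$. Hence $w_\gamma(\lambda)\in\mathcal R$ when $f$ is empty.

## 7.2 The function $\beta$

The 1-skeleton of $\mathcal L$ is a finite union of geodesic segments, rays and lines. Near a vertex we take $\beta=2\cosh d-2$, where $d$ is the distance to the vertex. Its Hessian is at least $2$ in all directions.

Along an edge, let $s$ be the arc length of the nearest point of the edge, and let $\varrho$ be the distance to the edge. If $s$ is measured from a vertex, then $\cosh d=\cosh s\cosh\varrho$. We may therefore continue $\beta$ by

$$\beta=h(s)\cosh\varrho+2\cosh\varrho-2.$$

Here $h\ge0$ equals $2\cosh s-2$ near the vertex, vanishes a little farther away, and satisfies $|h'|<1/4$. On the edge itself, the Hessian of $\beta$ on the normal plane is $h+2\ge2$.

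Increase $D$ so that all the vertices, and the supports of the functions $h$, lie in $\{\delta<D\}$. Multiply $\beta$ by a smooth cutoff which equals $1$ on a neighbourhood of $\{\delta\le D\}$ and vanishes for $\delta\ge D+1$. On a thin enough neighbourhood of the 1-skeleton, the gradient of the result is less than $1/2$, and its Hessian exceeds $1$ on a plane wherever $\delta\le D$. These open conditions persist for the nearby metrics of $X'$. For long slopes, $S\cap\{\delta\le D+1\}$ lies in this neighbourhood.

In the rest of each tube we take for $\beta$ a function of $r$, with slope less than $1/2$, equal to $r^2$ near $\{r\le1/10\}$ and to $0$ for $r\ge1$. The Hessian of $r^2$ is at least $2$ on the plane spanned by the radial and angular directions. This completes the construction.
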